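\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Stability for critical points of the log-Sobolev inequality]{Sharp dimension-free stability for critical points of the log-Sobolev inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how far a nonnegative approximate solution of the Euler--Lagrange equation of the logarithmic Sobolev inequality can be from a superposition of Gaussians. Our estimate holds with one universal constant, in every dimension and for every number of bubbles, and its joint dependence on the residual and on the number of bubbles is optimal. For a single bubble the rate is linear; this contains the dimension-free stability theorem for the inequality itself. For several bubbles the optimal exponent is $\frac12$. As applications we quantize the deficit of almost critical densities and prove a dimension-free {\L}ojasiewicz inequality.
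\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $\gamma$ be the standard Gaussian measure on $\R^n$. The logarithmic Sobolev inequality \cite{St,Fe,Gro} says that the deficit
$$\delta(f):=\frac12\int\frac{|\nabla f|^2}{f}\,d\gamma-\int f\log f\,d\gamma$$
of a probability density $f$ is nonnegative. It vanishes only when $f\,d\gamma$ is a translate of $\gamma$ \cite{Ca}. Since the inequality does not see the dimension, one wants a stability theory with the same property.

Indrei and Marcon \cite{IM} obtained a dimension-free Wasserstein estimate under two-sided bounds on $D^2\log f$, and Fathi, Indrei, and Ledoux \cite{FIL} replaced these bounds by a Poincar\'e inequality. Eldan, Lehec, and Shenfeld \cite{ELS} showed that mixtures of distant Gaussians obstruct such an estimate in general. Dolbeault, Esteban, Figalli, Frank, and Loss \cite{DEFFL} then proved an unconditional dimension-free estimate for $\sqrt f$ in $L^2$. See \cite{BDS} for a survey and \cite{DS} for recent work on the best constant.

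These results describe almost minimizers. A stronger form of stability describes almost \emph{critical points}, at all energy levels, where several extremals (``bubbles'') may coexist. For the Sobolev inequality this is Struwe's theorem \cite{Str}, made quantitative in \cite{CFM,FG,DSW}. Wei and Wu \cite{WW} studied the problem for the log-Sobolev inequality, and subcritical powers are treated in \cite{CFL}. These works rely on compactness arguments, and their constants depend in an unspecified way on the dimension and on the number of bubbles.

Here we solve the critical point problem for the log-Sobolev inequality, with the optimal dependence on all parameters at once.

\subsection{Main results}
Set $c_n:=n+\frac n2\log(2\pi)$ and
$$g_a(x):=(2\pi)^{-n/4}e^{-|x-a|^2/4},\qquad d\gamma_a:=g_a^2\,dx .$$
We write $\|\cdot\|$ for the norm of $L^2(dx)$, and define the energy and the \emph{residual}
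$$\E(u):=\int\big(2|\nabla u|^2-u^2\log u^2-c_nu^2\big)dx,\qquad R(u):=-2\Delta u-u\log u^2-c_nu .$$
Then $\delta(f)=\E(\sqrt f g_0)$, the log-Sobolev inequality reads $\E(u)\ge-\|u\|^2\log\|u\|^2$, and $R(g_a)=0$. Because $R(tu)=tR(u)-tu\log t^2$, a Lagrange multiplier can be absorbed in the amplitude. So $R(u)=0$ is the general Euler--Lagrange equation, and the mass $\|u\|^2$ should count the bubbles.

We normalize the Sobolev norm by
$$\|r\|_{H^1}^2:=\|r\|^2+\tfrac1n\|\nabla r\|^2,$$
so that $\|g_a\|_{H^1}^2=\frac54$ in every dimension. The dual norm satisfies $\|\cdot\|_{H^{-1}}\le\|\cdot\|$. Call $u$ \emph{admissible} if $0\le u\in H^1(\R^n)$ and $R(u)\in H^{-1}$. Finally, let
$$\omega(\tau):=\frac{\tau}{\log^{3/2}(e+1/\tau)},\qquad \omega(0):=0 .$$

\begin{thm}\label{main}
There is a universal constant $C$ with the following property. Let $n\ge1$, let $u$ be admissible with $m:=\|u\|^2\ge\frac12$, and put $\tau:=\sqrt m\,\|R(u)\|_{H^{-1}}$. Then there are $N\ge1$ and $a_1,\dots,a_N\in\R^n$ such that
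\begin{equation}\label{e:main}
\Big\|u-\Big(\sum_{i=1}^Ng_{a_i}^2\Big)^{1/2}\Big\|^2\le C\,m\,\omega(\tau).
\end{equation}
Moreover,
\begin{equation}\label{e:main2}
|m-N|\le Cm\tau,\qquad \|\min(g_{a_i},g_{a_j})\|^2\le C\omega(\tau)\quad(i\ne j).
\end{equation}
\end{thm}

The left side of \eqref{e:main} is the squared Hellinger distance between $u^2dx$ and $\sum_i\gamma_{a_i}$. We assume no upper bound on the energy and no closeness to a weakly interacting family. The condition $m\ge\frac12$ only keeps $u$ away from the solution $0$. In terms of the deficit the theorem takes the following form. For a smooth positive probability density $f$ with finite Fisher information, the first variation of $\delta$ and its size are
$$\delta'(f):=-\frac{\Delta f-x\cdot\nabla f}{f}+\frac{|\nabla f|^2}{2f^2}-\log f,\qquad \sigma(f)^2:=\int\big(\delta'(f)-\delta(f)\big)^2f\,d\gamma .$$

\begin{cor}\label{quant}
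If $\tau:=e^{\delta(f)}\sigma(f)<\infty$, then there is a uniform mixture $f_N\,d\gamma=\frac1N\sum_{i=1}^N d\gamma_{a_i}$ such that
$$\int\big(\sqrt f-\sqrt{f_N}\big)^2d\gamma\le C\omega(\tau),\qquad \big|Ne^{-\delta(f)}-1\big|\le C\tau .$$
\end{cor}

Below the mass of two bubbles the rate becomes linear.

\begin{thm}\label{one}
If $u$ is admissible and $\frac12\le m=\|u\|^2<2$, then, with $C$ universal,
$$\inf_{a\in\R^n}\|u-g_a\|_{H^1}\le\frac{C}{2-m}\,\|R(u)\|_{H^{-1}} .$$
\end{thm}

This implies the dimension-free log-Sobolev stability estimate of \cite{DEFFL} for $\delta(f)$, see Remark \ref{deffl}. For a bounded number of bubbles we also get an estimate in the customary form.

\begin{cor}\label{sum}
If $u$ is admissible, $\frac12\le\|u\|^2\le M$, and $\eps:=\|R(u)\|_{H^{-1}}\le1$, then the points of Theorem \ref{main} satisfy
$\|u-\sum_ig_{a_i}\|_{H^1}^2\le C_M\,\omega(\eps)$, where $C_M$ depends only on $M$.
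\end{cor}

The next result shows that \eqref{e:main} is optimal, logarithm included, in every dimension and for every number $N\geq2$ of bubbles.

\begin{thm}\label{sharp}
There are universal constants $c,C>0$ such that the following hold for all $n\ge1$.
\begin{enumerate}
\item[(i)] For every $N\ge2$ and $0<\tau\le c$ there is an admissible $u$ with mass $m\in[N/2,2N]$ and $\sqrt m\,\|R(u)\|\le\tau$ such that $\|u-(\sum_ig_{a_i}^2)^{1/2}\|^2\ge c\,m\,\omega(\tau)$ for every finite family $(a_i)$.
\item[(ii)] There are admissible $u_T$, defined for small $T>0$ and approaching in $H^1$ a sum of two bubbles with diverging centers as $T\to0$, such that
$$\|R(u_T)\|\le CT,\qquad \inf_{a,b}\|u_T-g_a-g_b\|\ge c\,T^{1/2}|\log T|^{-7/4}.$$
\end{enumerate}
\end{thm}

By (ii), the power of $\eps$ in Corollary \ref{sum} is optimal; we do not claim this for the power of the logarithm there. In \cite{WW} a linear $H^1$ estimate is stated for each fixed dimension and each fixed number of bubbles, for an equation that agrees with ours after a dilation and a change of amplitude. Theorem \ref{one} is the dimension-free form of the one-bubble case. Part (ii) shows that the linear estimate cannot hold for two bubbles.

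The proof in \cite{IM} bounds the derivative of a vector field and concludes from a Poincar\'e inequality that the field is almost constant. With several bubbles no useful Poincar\'e inequality is available. We work with the field $v=x+\nabla\log u^2$, which equals $a$ when $u=g_a$, and prove that its distribution is almost \emph{atomic}. A virial identity shows that the Dirichlet energy of $v$ on $\{|v-a|\le t\}$ is at most $3t\tau$, for all $a$ and $t$. The log-Sobolev inequality shows that a set of values of $v$ which carries little energy must have a definite amount of mass concentrated nearby. Iterating these two facts through the scales produces the atoms. All localization takes place in the range of $v$, using Gaussian kernels in place of coverings, and this is why the dimension does not appear. The classification of positive solutions \cite{dAMS,Tr} is not used; it is recovered as the case $\tau=0$.

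Section \ref{S2} contains the tools that we need. The three theorems and Corollary \ref{sum} are proved in \S\ref{S3}. In \S\ref{S4} we return to the deficit.

\section{Preliminaries}\label{S2}

Unless a dependence is indicated, $c$ and $C$ are positive universal constants. Balls $B(a,t)$ are closed, and $|Q|$ is the Hilbert--Schmidt norm of a matrix $Q$. The function $\omega$ is increasing and $\omega(2\tau)\le C\omega(\tau)$. For $h\in H^1(\gamma_a)$, integration by parts gives
\begin{equation}\label{e:gauss}
\E(hg_a)=\int\big(2|\nabla h|^2-h^2\log h^2\big)d\gamma_a .
\end{equation}
We mostly use the log-Sobolev inequality in the dual form that goes back to \cite{Fe}: for $r\in H^1$, $0\le W\in L^1(dx)$, and $\alpha>0$,
\begin{equation}\label{e:dual}
\int r^2(\log W+c_n)\,dx\le2\alpha\|\nabla r\|^2+\Big(\log\int W dx-\frac n2\log\alpha\Big)\|r\|^2 .
\end{equation}
For $W=r^2$ this is the log-Sobolev inequality for a dilate of $r$, and the general case follows from Jensen's inequality.

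Call $z$ \emph{regular} if it is smooth, positive, belongs to $H^2(\R^n)$, and $w:=R(z)/z$ is bounded. Put $d\mu:=z^2dx$. If $F$ is bounded and locally Lipschitz with $\int|\nabla F|^2d\mu<\infty$, then integration by parts gives
\begin{equation}\label{e:gs}
2\|\nabla(Fz)\|^2-\int F^2(\log z^2+c_n)\,d\mu=\int\big(2|\nabla F|^2+wF^2\big)d\mu .
\end{equation}
Together with \eqref{e:dual} for $\alpha=1$, this yields, for $0\le W\in L^1(\mu)$,
\begin{equation}\label{e:lsi}
\int F^2\log\frac{W}{\int W d\mu}\,d\mu\le\int\big(2|\nabla F|^2+wF^2\big)d\mu .
\end{equation}
If $0\le u\in C_c^\infty$ and $\phi:=u/z-1$, polarizing \eqref{e:gs} gives
\begin{equation}\label{e:rel}
\la R(u),u-z\ra=\int\Big(2|\nabla\phi|^2+w\phi(1+\phi)-2\phi(1+\phi)\log(1+\phi)\Big)d\mu .
\end{equation}

\begin{lem}\label{approx}
If $u\neq0$ is admissible, there are $0\le u_k\in C_c^\infty$ with $\|u_k\|=\|u\|$, $u_k\to u$ in $H^1$, and $R(u_k)\to R(u)$ in $H^{-1}$.
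\end{lem}

\begin{proof}
Write $t\log t^2=A_1(t)-A_0(t)$, where $A_0(t)=-t\log t^2$ for $t\le1/e$ and $A_0(t)=2/e$ otherwise. Then $A_0$ is nonnegative and nondecreasing, and $|A_1(t)|\le C_nt^{1+1/n}$. By the Sobolev embedding, $u\mapsto A_1(u)$ is continuous from $H^1$ to $L^2$. In particular $A_0(u)\in H^{-1}$.

Let $u_k=\theta_k\min(u,k)$ with standard cutoffs $\theta_k$. Then $0\le A_0(u_k)\le A_0(u)$ and $A_0(u_k)\to A_0(u)$ pointwise. The squared $H^{-1}$ norm of a nonnegative function is a double integral against a positive Bessel kernel, so $A_0(u_k)\to A_0(u)$ in $H^{-1}$ by dominated convergence. It remains to mollify the bounded, compactly supported functions $u_k$ and to multiply them by constants tending to $1$.
\end{proof}

Since $0\le A_0(u)\in H^{-1}$, the pairing $\la R(u),r\ra$ is given by the usual, absolutely convergent, integrals for every $r\in H^1$. For instance,
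\begin{equation}\label{e:testg}
\la R(u),g_a\ra=-2\int\frac u{g_a}\log\frac u{g_a}\,d\gamma_a .
\end{equation}

\begin{lem}\label{garding}
Let $u,z$ be admissible, $\|R(u)\|_{H^{-1}}\le1$, and $r=u-z$. Then
$$\|\nabla r\|^2\le\la R(u)-R(z),r\ra+Cn(1+\|r\|)\|r\|^2 .$$
Hence $\|r\|_{H^1}\le C\big(\|R(u)-R(z)\|_{H^{-1}}+\|r\|+\|r\|^{3/2}\big)$.
\end{lem}

\begin{proof}
By \eqref{e:testg} and Jensen's inequality, $t=\la u,g_a\ra$ satisfies $2t\log t\le\|g_a\|_{H^1}$, so $t\le2$. Thus $M:=\max(u,z)$ satisfies $\la M,g_a\ra\le2+\|r\|$ for all $a$. Apply \eqref{e:dual} to $rg_a$ with $W=Mg_a$ and $\alpha=\frac14$, and integrate in $a$. We have $\int g_a^2\,da=1$, $\int g_a\nabla g_a\,da=0$, $\int|\nabla g_a|^2da=\frac n4$, and $\int g_a^2\log g_a\,da\ge-Cn$. Therefore
$$\int r^2\log M\,dx\le\tfrac12\|\nabla r\|^2+Cn(1+\|r\|)\|r\|^2 .$$
The lemma follows, because $(u\log u^2-z\log z^2)r\le2(1+\log M)r^2$ by the mean value theorem.
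\end{proof}

The last tool is a variant of Talagrand's $L^1$--$L^2$ inequality, with its usual semigroup proof \cite{CL}.

\begin{lem}\label{tal}
If $h\in H^1(\gamma)$ and $\gamma(A)\le e^{-k}$ with $k>0$, then
$$\Var_\gamma(h)\le2\int_{A^c}|\nabla h|^2d\gamma+\frac4k\int_A|\nabla h|^2d\gamma .$$
\end{lem}

\begin{proof}
For the Ornstein--Uhlenbeck semigroup, $\Var_\gamma(h)=2\int_0^\infty e^{-2s}\int|P_s\nabla h|^2d\gamma\,ds$. Split $\nabla h=1_{A^c}\nabla h+1_A\nabla h$. On the first part use that $P_s$ is a contraction. On the second, Nelson's bound $\|P_s\|_{L^{1+e^{-2s}}\to L^2}\le1$ and H\"older's inequality gain the factor $\gamma(A)^{\tanh s}\le e^{-k(1-e^{-2s})/2}$ in the squared norm. Now integrate in $s$.
\end{proof}

\section{Proofs}\label{S3}

\subsection{Regularization}
One implicit step of the gradient flow turns a small residual in $H^{-1}$ into a small residual in a much stronger norm.

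\begin{prop}\label{reg}
There is a universal $\eps_0>0$ such that the following holds. If $u$ is admissible, $\|u\|^2\ge\frac12$, and $\|R(u)\|_{H^{-1}}\le\eps$ with $0<\eps\le\eps_0$, then there is a regular $z$ such that, with $w=R(z)/z$,
$$\|u-z\|_{H^1}^2+\int\big(w^2+|\nabla w|^2\big)z^2dx\le C\eps^2 .$$
\end{prop}

\begin{proof}
By Lemma \ref{approx} we may assume $u\in C_c^\infty$, at the cost of doubling $\eps$. Fix $\eta>0$ by $4\eta^2=e^{-64}$ and minimize
$$\E(z)+\|z\|^2+8\|z-u\|^2\quad\text{over }\{z\in H^1:\|z-u\|\le\eta\}.$$
A minimizing sequence $z_k$ may be taken nonnegative. It is bounded in $H^1$ by \eqref{e:dual} with $\alpha=\frac12$, so we may assume that it converges to some $z\ge0$ weakly, a.e., and in $L^{2+2/n}_{loc}$.

To see that $z$ is a minimizer, take $\rho$ with $\operatorname{supp}u\subset B(0,\rho)$ and $C$-Lipschitz functions with $\theta^2+\bar\theta^2=1$, $\theta=1$ on $B(0,\rho)$, and $\theta=0$ outside $B(0,\rho+1)$. Then
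$$\E(z_k)\ge\E(\theta z_k)+\E(\bar\theta z_k)-C\int_{\rho\le|x|\le\rho+1}z_k^2\,dx .$$
Since $\|\bar\theta z_k\|\le\eta<1$, we have $\E(\bar\theta z_k)\ge0$. Letting $k\to\infty$ and then $\rho\to\infty$, Fatou's lemma gives $\liminf\E(z_k)\ge\E(z)$. The other terms and the constraint are weakly lower semicontinuous.

The minimizer is nonzero and satisfies $R(z)=\Lambda(u-z)$ for some $\Lambda\ge8$, with $\Lambda=8$ if $\|z-u\|<\eta$. The equation is subcritical, so $z$ is $C^2$ and tends to $0$ at infinity. It is positive by the strong maximum principle of V\'azquez \cite{Va}, and hence smooth. Outside a large ball $\Delta z\ge z$, so $z$ decays exponentially, and the equation gives $z\in H^2$. The function $\phi:=u/z-1$ equals $-1$ outside a compact set, and $w=\Lambda\phi$. Thus $z$ is regular.

Put $r=u-z=\phi z$ and $d\mu=z^2dx$. We have $\log(1+\phi)/\phi\le2$ for $\phi\ge-\frac34$, and $2\phi(1+\phi)\log(1+\phi)\le1$ for $-1\le\phi\le0$. Consequently
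$$\Lambda\phi^2(1+\phi)-2\phi(1+\phi)\log(1+\phi)\ge\phi^2-2\cdot1_{\{\phi<-3/4\}} .$$
The set $\{\phi<-\frac12\}$ has $\mu$-measure at most $4\|r\|^2\le e^{-64}$, and $w\le0$ on it. If it is nonempty, use \eqref{e:lsi} with $W$ its indicator and $F=(-\phi-\frac12)_+$. This gives $64\int F^2d\mu\le2\int|\nabla\phi|^2d\mu$, so $2\mu(\phi<-\frac34)\le\int|\nabla\phi|^2d\mu$. By \eqref{e:rel},
$$\int\big(|\nabla\phi|^2+\phi^2\big)d\mu\le\la R(u),r\ra .$$
As $\la R(z),r\ra=\Lambda\|r\|^2\ge0$, Lemma \ref{garding} now gives $\|r\|_{H^1}^2\le C\la R(u),r\ra$. Hence $\|r\|_{H^1}\le C\eps$ and $\la R(u),r\ra\le C\eps^2$. For small $\eps_0$ the constraint is inactive, so $w=8\phi$, and the proof is complete.
\end{proof}

\subsection{Finding the atoms}\label{atoms}
In this subsection and the next, $z$ is regular, $w=R(z)/z$, the measure $d\mu=z^2dx$ has mass $m\ge\frac14$, and
\begin{equation}\label{e:hyp}
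\int\big(w^2+|\nabla w|^2\big)d\mu\le\eps^2,\qquad 0<\tau:=\sqrt m\,\eps\le\tau_0,
\end{equation}
where $\tau_0$ is a sufficiently small universal constant. Note that $\eps\le2\tau$. Let
$$v:=x+\nabla\log z^2,\qquad Q:=Dv=Id+D^2\log z^2 .$$
We push three measures forward by $v$:
$$\lambda(S):=\mu(v\in S),\qquad\kappa(S):=\int_{\{v\in S\}}|Q|^2d\mu,\qquad\nu(S):=\int_{\{v\in S\}}w^2d\mu .$$

The identity \eqref{e:div} below is familiar from quantum hydrodynamics and from the theory of Ricci solitons. We test it with a multiplier of Morawetz type, evaluated at $v$ and not at $x$.

\begin{lem}\label{virial}
For all $a\in\R^n$ and $t>0$ we have $\kappa(B(a,t))\le3t\tau$.
\end{lem}

\begin{proof}
With $V=-\log z^2$ we have $w=\Delta V-\frac12|\nabla V|^2+V-c_n$ and $Q=Id-D^2V$. Differentiating,
\begin{equation}\label{e:div}
\operatorname{div}(z^2Q)=-z^2\nabla w .
\end{equation}
Let $\zeta(y)=(y-a)/\sqrt{t^2+|y-a|^2}$. Then $|\zeta|\le1$ and $D\zeta\ge0$ everywhere, and $D\zeta\ge\frac1{3t}Id$ on $B(a,t)$. Test \eqref{e:div} with $\theta_k\,\zeta(v)$, where $\theta_k\uparrow1$ are cutoffs with $\|\nabla\theta_k\|_\infty\to0$. The term containing $\nabla\theta_k$ tends to zero, since $z^2Q=z^2Id+2zD^2z-2\nabla z\otimes\nabla z$ is integrable. Therefore
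$$\frac{\kappa(B(a,t))}{3t}\le\int\operatorname{tr}\big(Q\,D\zeta(v)\,Q\big)d\mu=\int\nabla w\cdot\zeta(v)\,d\mu\le\eps\sqrt m .\qedhere$$
\end{proof}

Write $S^s$ for the closed $s$-neighborhood of $S$. The use of Jensen's inequality in the next proof is the one behind the Bhattacharyya bound for mutual information, see e.g.\ \cite{KT}.

\begin{lem}\label{conc}
Let $S$ be a bounded Borel set with $\lambda(S)>0$, let $s>0$, and put
$$\beta:=\exp\Big(-\frac{3\kappa(S^s)}{s^2\lambda(S)}-\Big(\frac{\nu(S^s)}{\lambda(S)}\Big)^{1/2}\Big).$$
Then there are $y\in S^s$ and $t\ge s$ such that $\lambda\big(S^s\cap B(y,t)\big)\ge\beta t^2/(9s^2)$.
\end{lem}

\begin{proof}
Let $F=(1-\operatorname{dist}(v,S)/s)_+$ and $p=\int F^2d\mu\ge\lambda(S)$. The function $\psi(y)=(2\pi s^2)^{-n/4}e^{-|y|^2/4s^2}$ satisfies
$$\int\psi^2=1,\qquad\int\psi\nabla\psi=0,\qquad\int\nabla\psi\otimes\nabla\psi=\frac{Id}{4s^2},$$
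and $\int\psi(y-b)\psi(y'-b)\,db=e^{-|y-y'|^2/8s^2}$. For $b\in\R^n$ set
$$F_b=F\,\psi(v-b),\qquad W_b=1_{S^s}(v)\,\psi(v-b),\qquad Z(b)=\int W_b\,d\mu .$$
At almost every point $x$,
$$\int|\nabla F_b|^2db=|\nabla F|^2+\frac{F^2|Q|^2}{4s^2}\le\frac5{4s^2}|Q|^2\,1_{S^s}(v).$$
Since $\kappa(S^s)<\infty$ by Lemma \ref{virial}, we may apply \eqref{e:lsi} to $F_b$ and $W_b$. Integrate in $b$; all integrals converge because $S^s$ is bounded. Using $|\int wF^2d\mu|\le\sqrt{p\,\nu(S^s)}$ and then Jensen's inequality in $b$, we find
\begin{align*}
-\frac{5\kappa(S^s)}{2s^2}-\sqrt{p\,\nu(S^s)}&\le\int F^2\int\psi(v-b)^2\log\frac{Z(b)}{\psi(v-b)}\,db\,d\mu\\
&\le\int F^2\log\Big(\int_{S^s}e^{-|v-y'|^2/8s^2}d\lambda(y')\Big)d\mu .
\end{align*}
Dividing by $p$, we see that some $y\in S^s$ satisfies
$$\beta\le\int_{S^s}e^{-|y-y'|^2/8s^2}d\lambda(y')=\int_0^\infty e^{-\xi}\,\lambda\big(S^s\cap B(y,s\sqrt{8\xi})\big)\,d\xi .$$
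If the conclusion failed for all $t\ge s$, the last integral would be strictly less than $\frac\beta9\int_0^\infty e^{-\xi}(1+8\xi)\,d\xi=\beta$.
\end{proof}

Put $\ell:=\log(1/\tau)$ and $\varrho:=\tau^{3/5}$. We call $a\in\R^n$ an \emph{atom} if $\lambda(B(a,\varrho))\ge\frac1{100}$.

\begin{lem}\label{extract}
Let $S$ be a bounded Borel set and $s\ge\varrho$. If $S^{2s}$ contains no atom, then
$$\lambda(S)\le\frac{30\,\kappa(S^s)}{\ell s^2}+\nu(S^s).$$
\end{lem}

\begin{proof}
Suppose not. Let $S_0=S$ and $s_k=2^{-k}s$. We construct sets $S_k=S_{k-1}^{s_{k-1}}\cap B(y_k,t_k)$, $k\ge1$, with
\begin{equation}\label{e:ind}
y_k\in S_{k-1}^{s_{k-1}},\qquad t_k\ge s_{k-1},\qquad\lambda(S_k)\ge\tau^{1/5}\,t_k^2/s_{k-1}^2 .
\end{equation}
For the pair $(S,s)$ we have $\beta\ge\tau^{1/10}/e\ge9\tau^{1/5}$, so Lemma \ref{conc} provides $S_1$, and $t_1\ge s\ge\varrho$.

Assume that $S_k$ has been found and that $t_k\ge\varrho$. Then $S_k^{s_k}\subset B(y_k,\frac32t_k)$, so Lemma \ref{virial} and \eqref{e:ind} give
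$$\frac{3\kappa(S_k^{s_k})}{s_k^2\lambda(S_k)}\le\frac{54\,\tau^{4/5}}{t_k}\le54\,\tau^{1/5}\le1,\qquad\frac{\nu(S_k^{s_k})}{\lambda(S_k)}\le\frac{4\tau^2}{\tau^{1/5}}\le1 .$$
Lemma \ref{conc} for the pair $(S_k,s_k)$ now has $\beta\ge e^{-2}$. It provides $S_{k+1}$ satisfying \eqref{e:ind}, and even
$$\lambda(S_{k+1})\ge\frac{t_{k+1}^2}{100\,s_k^2}\ge\frac1{100}.$$
We cannot have $t_k\ge\varrho$ for all $k$, since \eqref{e:ind} would then force $\lambda(S_k)\to\infty$. So $t_k<\varrho$ for some $k\ge2$. For the first such $k$, the point $y_k$ is an atom in $S^{2s}$, a contradiction.
\end{proof}

\subsection{Several bubbles}

\begin{prop}\label{core}
Under \eqref{e:hyp}, the conclusions \eqref{e:main} and \eqref{e:main2} hold for $z$.
\end{prop}

\begin{proof}
For $a\in\R^n$ and $t>0$ define
$$F_{a,t}:=\min\big\{1,(2-|v-a|/t)_+\big\},\qquad h_{a,t}:=F_{a,t}\,z/g_a .$$
By the definition of $v$ and by Lemma \ref{virial},
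\begin{equation}\label{e:h}
g_a\nabla h_{a,t}=z\Big(\nabla F_{a,t}+\tfrac12F_{a,t}(v-a)\Big),\qquad\int|\nabla F_{a,t}|^2d\mu\le\frac{6\tau}t .
\end{equation}

\emph{Step 1: atoms are very close or very far.} Let $a$ be an atom, $h=h_{a,\varrho}$, and $p=\int h^2d\gamma_a\ge\frac1{100}$. By the Cauchy--Schwarz inequality, the Gaussian Poincar\'e inequality, and \eqref{e:h},
$$p\,\gamma_a(h=0)\le\Var_{\gamma_a}(h)\le12\tau/\varrho+2\varrho^2p .$$
Hence
\begin{equation}\label{e:small}
\gamma_a\big(|v-a|\ge2\varrho\big)\le C\tau^{2/5}\le\tau^{1/3}.
\end{equation}
If $a,b$ are atoms and $|a-b|\ge4\varrho$, the sets $\{|v-a|\ge2\varrho\}$ and $\{|v-b|\ge2\varrho\}$ cover $\R^n$, so $\|\min(g_a,g_b)\|^2\le2\tau^{1/3}$. On the other hand, for a standard normal variable $\xi$,
\begin{equation}\label{e:min}
\|\min(g_a,g_b)\|^2=2\,\mathbb P\big(\xi>|a-b|/2\big).
\end{equation}
As $\mathbb P(\xi>\sqrt\ell/2)\ge c\,\tau^{1/8}/\sqrt\ell$, it follows that $|a-b|\ge\sqrt\ell$.

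Atoms exist: otherwise Lemmas \ref{extract} and \ref{virial}, with $S=B(0,s)$ and $s\to\infty$, would give $m\le\eps^2$. Let $a_1,\dots,a_N$ be a maximal family of atoms with mutual distances at least $4\varrho$. Then $1\le N\le100m$, the $a_i$ are $\sqrt\ell$-separated, and every atom is within $4\varrho$ of one of them.

\emph{Step 2: the mass between the atoms.} Let $D(y)=\min_i|y-a_i|$ and $L=\sqrt\ell/8$. For $t\ge8\varrho$, Lemma \ref{extract} applies with $s=t/8$ to every Borel subset of $\{t\le D\le2t\}$. Applying it to the whole set and using Lemma \ref{virial} on the balls $B(a_i,3t)$, we get
$$\lambda(t\le D\le2t)\le\frac{CN\tau}{\ell t}+\nu(t/2\le D\le3t).$$
Summing over $t=2^jL$, $j\ge0$,
\begin{equation}\label{e:far}
\lambda(D\ge L)\le\frac{CN\tau}{\ell L}+C\eps^2\le CN\omega(\tau).
\end{equation}
On $B(a_i,4L)$ we have $D(y)=|y-a_i|$. So the same argument for a single shell gives
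\begin{equation}\label{e:shell}
\mu\big(t\le|v-a_i|\le2t\big)\le\frac{C\tau}{\ell t}+\eps^2,\qquad8\varrho\le t\le2L .
\end{equation}
Multiplying by $4t^2$ and summing over dyadic $t$,
\begin{equation}\label{e:second}
\int_{\{8\varrho\le|v-a_i|\le2L\}}|v-a_i|^2d\mu\le\frac{C\tau L}\ell+CL^2\eps^2\le\frac{C\tau}L .
\end{equation}

\emph{Step 3: each atom carries one bubble.} Let $F_i=F_{a_i,L}$, $h_i=h_{a_i,L}$, $p_i=\int F_i^2d\mu\ge\frac1{100}$, and $A_i=\{|v-a_i|\ge8\varrho\}$. By \eqref{e:h} and \eqref{e:second},
\begin{equation}\label{e:grad}
\int_{A_i^c}|\nabla h_i|^2d\gamma_{a_i}\le16\,\tau^{6/5}p_i,\qquad\int_{A_i}|\nabla h_i|^2d\gamma_{a_i}\le\frac{C\tau}L .
\end{equation}
By \eqref{e:gauss}, the log-Sobolev inequality, and Jensen's inequality,
$$0\le\E(F_iz)+p_i\log p_i\le2\int|\nabla h_i|^2d\gamma_{a_i}\le C\tau p_i .$$
By \eqref{e:gs}, \eqref{e:h}, and \eqref{e:shell} with $t=L$,
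$$|\E(F_iz)|=\Big|\int\big(2|\nabla F_i|^2+wF_i^2-F_i^2\log F_i^2\big)d\mu\Big|\le C\tau+\eps\sqrt{p_i}\le C\tau p_i .$$
Thus $|\log p_i|\le C\tau$, and so $|p_i-1|\le C\tau$.

Next, $\gamma_{a_i}(A_i)\le e^{-\ell/3}$ by \eqref{e:small}. Lemma \ref{tal} and \eqref{e:grad} give
$$\Var_{\gamma_{a_i}}(h_i)\le C\tau^{6/5}+\frac{C\tau}{\ell L}\le C\omega(\tau).$$
The mean of $h_i$ is nonnegative and its square is $p_i-\Var_{\gamma_{a_i}}(h_i)=1+O(\tau)$. Therefore
\begin{equation}\label{e:piece}
\|F_iz-g_{a_i}\|^2=\int(h_i-1)^2d\gamma_{a_i}\le C\omega(\tau).
\end{equation}

\emph{Step 4: summation.} At each point at most one $F_i$ is nonzero, so $\sum_iF_iz=(\sum_iF_i^2z^2)^{1/2}$. By the triangle inequality in $\R^N$, \eqref{e:far}, and \eqref{e:piece},
$$\Big\|z-\Big(\sum_ig_{a_i}^2\Big)^{1/2}\Big\|^2\le2\lambda(D\ge L)+2\sum_i\|F_iz-g_{a_i}\|^2\le CN\omega(\tau).$$
Likewise $|m-N|\le\lambda(D\ge L)+\sum_i|p_i-1|\le CN\tau$. Finally, $\min(g_{a_i},g_{a_j})\le|F_iz-g_{a_i}|+|F_jz-g_{a_j}|$ for $i\ne j$. Since $N\le100m$, all the claims follow.
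\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\tau$ exceeds a fixed universal constant, any single bubble will do. Otherwise let $\eps=\|R(u)\|_{H^{-1}}\le2\tau$, and assume first that $\eps>0$. Proposition \ref{reg} gives a regular $z$ with $\|u-z\|\le C\eps$, hence with $|\|z\|^2-m|\le C\tau$, which satisfies \eqref{e:hyp} with $C\eps$ in place of $\eps$. Proposition \ref{core} and the bound $\eps^2\le C\omega(\tau)$ give the result.

If $\eps=0$, the same argument applies with any small positive number in place of $\eps$. Let that number tend to zero. Then eventually $N=m$. The points $a_i$ stay bounded by \eqref{e:main}, while distinct ones move apart by \eqref{e:main2}. So $N=1$ and $u=g_a$ for some $a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sum}]
Write $g_i=g_{a_i}$ and $U=\sum_ig_i$. By \eqref{e:main2}, $N\le C_M$. Pointwise,
$$0\le U-\Big(\sum_ig_i^2\Big)^{1/2}\le\sum_{i\ne j}\min(g_i,g_j),$$
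$$|R(U)|=2\sum_ig_i\log\frac U{g_i}\le2\sum_{i\ne j}\Big(\min(g_i,g_j)+g_i\log_+\frac{g_j}{g_i}\Big).$$
Let $b=|a_i-a_j|/2$. Under $\gamma_{a_i}$, the function $\log(g_j/g_i)$ has the law of $b(\xi-b)$. Since $\mathbb P(\xi>b+t)\le e^{-bt}\,\mathbb P(\xi>b)$ for $t\geq0$, \eqref{e:min} gives $\|g_i\log_+(g_j/g_i)\|\le\|\min(g_i,g_j)\|$. By Theorem \ref{main}, $\|u-U\|^2+\|R(U)\|^2\le C_M\omega(\eps)$. Now apply Lemma \ref{garding} with $z=U$.
\end{proof}

\subsection{One bubble}
Theorem \ref{main} supplies the global step. In the local step we split the perturbation according to its height, an idea taken from \cite{DEFFL}.

\begin{proof}[Proof of Theorem \ref{one}]
By Lemma \ref{approx} we may assume $u\in C_c^\infty$. Let $\eps=\|R(u)\|_{H^{-1}}$. By \eqref{e:dual} with $\alpha=\frac12$ we have $\|\nabla u\|^2\le\la R(u),u\ra+Cn$, so $\|u\|_{H^1}\le C(1+\eps)$. We may therefore assume $\eps\le c(2-m)$ with $c$ small. Then $N=1$ in Theorem \ref{main}, and $d:=\inf_a\|u-g_a\|\le C\sqrt\eps$ is as small as we wish. The infimum is attained, say at $a=0$.

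Let $\phi=u/g_0-1$. Minimality gives $\int x\phi\,d\gamma=0$. From \eqref{e:testg} and $0\le(1+\phi)\log(1+\phi)-\phi\le\phi^2$ we get $|\int\phi\,d\gamma|\le\eps+d^2$. Write $\phi_1=\min(\phi,1)$ and $\phi_2=(\phi-1)_+$, and let $|\cdot|_2$ be the norm of $L^2(\gamma)$. Considering $\phi\le1$ and $\phi>1$ separately, we find a universal $K$ with
$$2\phi(1+\phi)\log(1+\phi)\le2\phi_1^2+K|\phi_1|^3+\phi_2^2\log\phi_2^2+K\phi_2^2 .$$
Use \eqref{e:lsi} for $z=g_0$, once with $(F,W)=(\phi_1,e^{4K|\phi_1|})$ and once with $(F,W)=(\phi_2,\phi_2^2)$. As $|\phi_1|\le1$, this gives
$$K\int|\phi_1|^3d\gamma\le\tfrac12|\nabla\phi_1|_2^2+Cd^3,\qquad\int\phi_2^2\log\phi_2^2\,d\gamma\le2|\nabla\phi_2|_2^2+|\phi_2|_2^2\log d^2 .$$
By \eqref{e:rel},
$$\la R(u),u-g_0\ra\ge\tfrac32|\nabla\phi_1|_2^2-2|\phi_1|_2^2+(\log d^{-2}-K)|\phi_2|_2^2-Cd^3 .$$
Let $\Pi$ be the projection onto affine functions in $L^2(\gamma)$. The Hermite expansion gives $|\nabla\phi_1|_2^2\ge2|\phi_1|_2^2-2|\Pi\phi_1|_2^2$, and we have $|\Pi\phi_1|_2\le|\phi_2|_2+\eps+d^2$. For small $d$ it follows that
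$$\la R(u),u-g_0\ra\ge|\phi_1|_2^2+|\phi_2|_2^2-C\eps^2-Cd^3\ge\tfrac14d^2-C\eps^2 .$$
By Lemma \ref{garding}, $\|u-g_0\|_{H^1}\le C(\eps+d)$, so the left side is at most $C\eps(\eps+d)$. Hence $d\le C\eps$ and $\|u-g_0\|_{H^1}\le C\eps$.
\end{proof}

\subsection{Sharpness}
The functions $(1+t)g_0$ show that the linear rate in Theorem \ref{one} is optimal. For Theorem \ref{sharp} we build a chain of bubbles in which the attractions exerted on each bubble by its two neighbors almost cancel.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let first $n=1$ and $g_*=g_0(0)$. Positive solutions of $R(q)=0$ have the first integral
$$q'^2+q^2\log(q/g_*)=-T .$$
For small $T\ge0$ let $q_T$ be the solution with its maximum at $0$. Thus $q_0=g_0$. For $T>0$, $q_T$ is even and periodic, with period $2X_T$ and a minimum value $s$ given by $s^2\log(g_*/s)=T$. The maximum $q_T(0)$ is a smooth function of $T$ up to $T=0$, so $T\mapsto q_T$ is Lipschitz with values in $C^2([-1,1])$. Put $\alpha=2\sqrt{\log(1/s)}$. As $T\to0$,
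\begin{equation}\label{e:asym}
\frac{s^2}\alpha\asymp\omega(T),\qquad X_T=\int_s^{q_T(0)}\frac{dy}{\sqrt{y^2\log(g_*/y)-T}}\sim\alpha .
\end{equation}
Where $q_T$ is small we have $q_T''\ge q_T$, so $q_T\le Ce^{-x}$ on $[0,X_T]$. With the first integral, this shows that $q_T-g_0$ tends to $0$ in $H^1(0,X_T)$. Call the interval of length $2/\alpha$ centered at a minimum point a \emph{neck}. Rescaling the equation, we obtain
\begin{equation}\label{e:neck}
s^{-1}q_T(X_T+y/\alpha)\to\cosh(y/2)\quad\text{uniformly for }|y|\le1 .
\end{equation}

We claim that for small $T$, every $G=(\sum_ig_{a_i}^2)^{1/2}$ satisfies
\begin{equation}\label{e:claim}
\int_{\rm neck}(q_T-G)^2dx\ge c\,s^2/\alpha .
\end{equation}
Otherwise, along a sequence $T\to0$, the rescaled functions $G$ also converge to $\cosh(y/2)$ in $L^2(-1,1)$. In particular $G\le2s$ somewhere on the neck. This forces $|x-a_i|^2\ge\alpha^2-C$ on the neck, for every $i$. Hence
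$$(G^2)''=\sum_i\big(|x-a_i|^2-1\big)g_{a_i}^2\ge(\alpha^2-C)G^2$$
there. In the limit, $\rho=\cosh^2(y/2)$ would satisfy $\rho''\ge\rho$. But $\rho''=\rho-\frac12$, which proves \eqref{e:claim}.

(i) For small $\theta>0$ let $T_k=\theta\min(k,N-k)/N$, $0\le k\le N$. Choose $x_1<\dots<x_N$ with $x_{k+1}-x_k=2X_{T_k}$. Let $u$ equal $q_{T_k}(x-x_k)$ on $[x_k,x_{k+1}]$, $g_{x_1}$ to the left of $x_1$, and $g_{x_N}$ to the right of $x_N$. On each interval $|x-x_k|\le1$, modify $u$ by passing from $q_{T_{k-1}}(x-x_k)$ to $q_{T_k}(x-x_k)$ with a fixed smooth cutoff. The residual is $O(\theta/N)$ on these $N$ intervals and vanishes elsewhere. Also $m/N\to1$ as $\theta\to0$, uniformly in $N$. So $\sqrt m\,\|R(u)\|\le C\theta$. At least $N/4$ of the necks have $T_k\ge\theta/4$, and \eqref{e:claim} and \eqref{e:asym} give $\|u-G\|^2\ge cN\omega(\theta)$. Take $\theta=\tau/C$.

For $n\ge2$ use $u\otimes g_0$, with $g_0$ on $\R^{n-1}$. Its residual is $R(u)\otimes g_0$. Taking the $L^2$ norm in the last $n-1$ variables does not increase distances, and it maps $(\sum_ig_{a_i}^2)^{1/2}$ to a function of the same form on $\R$. So the lower bound persists.

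(ii) Take $N=2$, $T_1=T$, and $x_2=-x_1=X_T$ above, and let $u_T=u\otimes g_0$. Then $\|R(u_T)\|\le CT$, the neck is centered at $0$, and $u-g_{X_T}-g_{-X_T}\to0$ in $H^1(\R)$. Note that $s\alpha^{-5/2}\asymp T^{1/2}|\log T|^{-7/4}$.

Suppose that $\|u_T-g_a-g_b\|=o(s\alpha^{-5/2})$ along a sequence $T\to0$. Integrating against $g_0$ in the last $n-1$ variables, we get $\|u-U\|=o(s\alpha^{-5/2})$ on $\R$, where $U=c_+g_{b_+}+c_-g_{b_-}$ and $0<c_\pm\le1$. Since $\la U,g_{\pm X_T}\ra\to1$, after relabeling we have $c_\pm\to1$ and $b_\pm\mp X_T\to0$. By \eqref{e:asym}, $g_{b_\pm}(y/\alpha)=g_{b_\pm}(0)e^{\pm y/2+o(1)}$ for $|y|\le1$, and then \eqref{e:neck} forces $g_{b_\pm}(0)/s\to\frac12$. Thus, on the neck, $U\asymp s$ and
$$R(U)=2\sum_\pm c_\pm g_{b_\pm}\log(g_{b_\pm}/U)\le-cs,\qquad R(u)=0 .$$
Test the difference with $\chi(\alpha x)$, for a fixed nonzero $0\le\chi\in C_c^\infty(-1,1)$, and move both derivatives onto $\chi$. For $t\asymp s$ the derivative of $t\log t^2$ is $O(\alpha^2)$, so
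$$\frac{cs}\alpha\le C\alpha^2\int_{\rm neck}|u-U|\,dx\le C\alpha^{3/2}\|u-U\|=o\Big(\frac s\alpha\Big).$$
This contradiction completes the proof.
\end{proof}

\section{Controlling the deficit}\label{S4}

Let $f$ be as in Corollary \ref{quant} and put $u=e^{\delta(f)/2}\sqrt f\,g_0$. A direct computation gives $R(u)=(\delta'(f)-\delta(f))u$. So $u$ is admissible, and
\begin{equation}\label{e:dict}
m=e^{\delta(f)}\ge1,\qquad\|R(u)\|=\sqrt m\,\sigma(f),\qquad\la R(u),u\ra=\E(u)=0 .
\end{equation}

\begin{proof}[Proof of Corollary \ref{quant}]
Apply Theorem \ref{main} to $u$, and let $G=(\sum_ig_{a_i}^2)^{1/2}$, so that $\|G\|=\sqrt N$. The first claim follows from $\|u/\sqrt m-G/\sqrt N\|\le2\|u-G\|/\sqrt m$, and the second from \eqref{e:main2}.
\end{proof}

Thus the only levels at which the deficit admits sequences with $\sigma\to0$ are among $0,\log2,\log3,\dots$, even if the dimension varies along the sequence. Below the level $\log2$ we get a {\L}ojasiewicz inequality.

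\begin{cor}\label{loj}
If $\delta(f)<\log2$, then, with $C$ universal,
$$\delta(f)\le\frac{C\,\sigma(f)^2}{(2-e^{\delta(f)})^2}.$$
\end{cor}

\begin{proof}
We may assume $\sigma(f)<\infty$. Let $r=u-g_a$. By \eqref{e:testg}, the inequality $t\log t\ge t-1$, and \eqref{e:dict}, we have $2\la r,g_a\ra\le-\la R(u),g_a\ra=\la R(u),r\ra$. Hence
$$\delta(f)\le m-1=2\la r,g_a\ra+\|r\|^2\le\|R(u)\|\,\|r\|+\|r\|^2 .$$
Take the infimum over $a$ and use Theorem \ref{one}.
\end{proof}

\begin{rem}\label{deffl}
Theorem \ref{one} contains the estimate
$$\delta(f)\ge c\,\inf_a\|\sqrt fg_0-g_a\|^2$$
of \cite{DEFFL}. It suffices to consider $0<\delta:=\delta(f)\le1$. The functional $\E$, extended by $+\infty$ outside $H^1$, is nonnegative on the unit sphere of $L^2$. It is lower semicontinuous there, because its sublevel sets are bounded in $H^1$ by \eqref{e:dual}. Ekeland's principle gives a unit vector $z\ge0$ with $\E(z)\le\delta$ and $\|z-\sqrt fg_0\|\le\sqrt\delta$ such that
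$$\E(z')\ge\E(z)-\sqrt\delta\,\|z'-z\|$$
for all nonnegative unit vectors $z'$. Since $\E(|z'|)=\E(z')$, this holds for all unit vectors. Differentiating along $(z+t\psi)/\|z+t\psi\|$ with $\psi\in C_c^\infty$ gives $\|R(z)-\E(z)z\|\le\frac12\sqrt\delta$. So $\|R(z)\|\le2\sqrt\delta$, and Theorem \ref{one} gives $\inf_a\|z-g_a\|\le C\sqrt\delta$.
\end{rem}

\end{document}
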